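\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[a4paper,scale={0.72,0.76}]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbB}{\mathbb B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\gL}{\Lambda}
\newcommand{\go}{\omega}
\newcommand{\ind}{\mathbf 1}
\newcommand{\good}{\mathrm{Good}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Localization among correlated obstacles]{Localization of a simple random walk among correlated obstacles with finite energy}
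\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a simple random walk on $\Z^d$, $d\ge1$, killed by quenched soft obstacles. The only assumption on the obstacles is finite energy: given all other sites, each site is occupied with a probability bounded away from zero and one. We assume no independence, no decay of correlations and no translation invariance. We prove that, with high probability, the walk conditioned to survive up to time $n$ reaches a single island selected by the environment within an arbitrarily small fraction of the time, and stays there. At any given later time it lies within distance $(\log n)^{1/d+o(1)}$ of one site, and this exponent is optimal. Its endpoint is distributed according to the principal eigenfunction of the island. The theorem covers all Gibbs fields with summable interaction, at every temperature, and any obstacle set perturbed by a small independent noise. The main tool is a relative Wegner estimate, obtained by adding obstacles one at a time, which takes the place of extreme value theory.
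\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A random walk that must survive for a long time among random obstacles is expected to travel to a rare region with very few obstacles, called an island, and to wait there. This is the pinning effect of Sznitman~\cite{Sz98}, and the intermittency of the parabolic Anderson model~\cite{Ko16}. Its sharpest form is the \emph{one-island property}: the medium selects a single region, although many regions are equally good to leading order.

The published proofs of this property rely on the specific law of the medium. For independent potentials with Pareto or doubly exponential tails, they go through the extreme value statistics of the medium~\cite{KLMS09,BKS18}. For hard Bernoulli obstacles in dimension $d\ge2$, Ding and Xu~\cite{DX19,DX20} use independence and a quantitative shape theorem for the cost of travelling. Poisat and Simenhaus~\cite{PS20,PS22} treat a correlated medium, namely soft obstacles on $\Z$ separated by independent power-law gaps, where the best gap is read from a limiting Poisson process. They also point out that uniqueness of the island was open for soft Bernoulli obstacles on the line. One is left to ask how far the phenomenon extends, and which feature of the disorder produces it.

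In this paper we show that a little local randomness is enough, whatever the correlations. Our assumption is the uniform version of the finite energy condition, known from uniqueness theorems in percolation~\cite{NS81,BK89}. Under this assumption alone, and in every dimension, we obtain the following.
\begin{itemize}
\item The conditioned walk is confined to a single box of polylogarithmic size during the time interval $[\kappa n,n]$, for any fixed $\kappa>0$. We identify the law of its endpoint and the exponent of its spread. See Theorem~\ref{thm:main}.
\item If the medium is translation invariant, this box is at distance $n^{1-o(1)}$ from the origin. See Theorem~\ref{thm:far}.
\end{itemize}

At this level of generality, the survival probability need not have deterministic asymptotics, Lyapunov exponents need not exist, and good islands may come in clusters. We therefore never compute the quality of an island. We only compare it with the quality that it would need in order to beat the rest of the medium.

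The conditioned walk is also a directed polymer in dimension $1+d$ that is repelled by a family of defect lines. In this language, we prove that the polymer chooses one channel between the lines, for any arrangement of the lines with finite energy.

\section{Model and results}

\subsection{Definition of the model}

\noindent{\it Random walk and obstacles.} Let $(S_k)_{k\ge0}$ be the simple random walk on $\Z^d$ started at the origin, with transition matrix $P$. An environment is an element $\go\in\{0,1\}^{\Z^d}$. A site $x$ is an \emph{obstacle} if $\go(x)=1$ and is \emph{vacant} otherwise. Fix $\beta\in(0,\infty)$. At each visit to an obstacle at a positive time, the walk is killed with probability $1-e^{-\beta}$. The \emph{weight} of a nearest-neighbour path $\gamma=(\gamma_0,\dots,\gamma_k)$ is
\begin{equation}
w(\gamma)=\prod_{i=1}^k\frac{e^{-\beta\go(\gamma_i)}}{2d}.
\end{equation}
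We write $Z_k(x,y)$ for the total weight of the paths of length $k$ from $x$ to $y$. The survival probability is $Z_n=\sum_yZ_n(0,y)$, and the law of the walk conditioned to survive up to time $n$ is $\mu_n(\gamma)=w(\gamma)/Z_n$.

\medskip
\noindent{\it Assumption on the obstacles.} The environment has a law $\bbP$ with \emph{finite energy}: for some $p\in(0,\frac12]$,
\begin{equation}\label{eq:FE}
p\le\bbP\big(\go(x)=1\,\big|\,\go(y),\,y\ne x\big)\le1-p\qquad\text{a.s., for every }x\in\Z^d.
\end{equation}
Let $\go^x$ be the environment $\go$ with the state of $x$ reversed. By~\eqref{eq:FE}, conditionally on the environment outside a finite set $Q$, the following three facts hold. Each pattern on $Q$ has probability between $p^{|Q|}$ and $(1-p)^{|Q|}$. The number of obstacles in $Q$ dominates a binomial variable with parameters $|Q|$ and $p$. Finally,
\begin{equation}\label{eq:flip}
\bbP(\go)\le p^{-1}\,\bbP(\go^x),\qquad x\in Q.
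\end{equation}

\medskip
\noindent{\it Notation.}
\begin{itemize}
\item {\bf (Geometry)} Distances refer to the supremum norm $|\cdot|$. A \emph{box} is a product of finite integer intervals. We set $\bbB_n=[-n,n]^d\cap\Z^d$ and $L=\log n$.
\item {\bf (Potential)} We set $b=e^\beta-1$ and $W=e^{\beta\go}=1+b\go$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and the norm of $\ell^2(\Z^d)$, and $\|f\|_W^2=\langle f,Wf\rangle$.
\item {\bf (Constants)} The positive constants $c,C$ may change from line to line. They depend only on $d,\beta,p$ and on the parameters $\kappa,a$ of Theorem~\ref{thm:main}. Throughout, $n$ is large in terms of these quantities.
\end{itemize}

\subsection{Results}
For a box $U$, let $\gL_U$ be the largest number $\gL$ for which the problem
\begin{equation}\label{eq:eig}
Pf=\gL Wf\ \text{ in }U,\qquad f=0\ \text{ outside }U
\end{equation}
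has a nonzero solution. Let $f_U$ be the corresponding positive solution with $\|f_U\|_W=1$.

\begin{theorem}[One island]\label{thm:main}
Let $d\ge1$ and $\kappa,a\in(0,\frac12)$, and assume~\eqref{eq:FE}. For $n$ large enough, with $\bbP$-probability at least $1-\exp(-(\log n)^c)$, there are a box $B_n$ with sides at most $(\log n)^8$ and a site $z_n\in B_n$, both determined by the environment, such that the following holds.
\begin{enumerate}
\item[(i)] $\mu_n\big(S_k\in B_n\text{ for all }k\in[\kappa n,n]\big)\ge1-1/n$.
\item[(ii)] For every $k\in[\kappa n,n]$,
\[
\mu_n\big(|S_k-z_n|\le(\log n)^{1/d+a}\big)\ge1-\exp(-(\log n)^c).
\]
\item[(iii)] The law of $S_n$ under $\mu_n$ is within $1/n$, in total variation, of the probability measure proportional to $f_{B_n}$ on the sites with the parity of $n$. Moreover, $\max_y\mu_n(S_n=y)\le C/\log n$.
\end{enumerate}
\end{theorem}

The last bound shows that the exponent $1/d$ in (ii) cannot be lowered.

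\begin{theorem}[Distance to the island]\label{thm:far}
If in addition $\bbP$ is translation invariant, then $|z_n|\ge n(\log n)^{-110d}$ with $\bbP$-probability tending to one.
\end{theorem}

\subsection{Comments}
\begin{enumerate}
\item {\bf (Examples)} Condition~\eqref{eq:FE} holds for every Gibbs measure on $\{0,1\}^{\Z^d}$ whose interaction satisfies $\sup_x\sum_{A\ni x}\|\Phi_A\|_\infty<\infty$. This includes the Ising model at and below its critical temperature, long-range Ising models, and spin glasses with bounded finite-range couplings. It also holds for an \emph{arbitrary} set, random or not, once each site is independently resampled by a fair coin with probability $2p$. The initial set may be, for instance, a level set of the Gaussian free field, a quasi-periodic set or a renewal set.

\item {\bf (Role of the assumption)} Neither inequality in~\eqref{eq:FE} can be dropped. Indeed, each of the constant environments $\go\equiv0$ and $\go\equiv1$ satisfies one of them, and leaves the walk diffusive. The power-law renewal sets of~\cite{PS22} do not satisfy~\eqref{eq:FE}, and their islands have polynomial size. Theorem~\ref{thm:main} thus complements the results of that paper and does not contain them.

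\item {\bf (Bernoulli obstacles)} For independent obstacles, the leading asymptotics of $Z_n$ go back to~\cite{An95,Sz98}, and localization in a family of small pockets to~\cite[Chapter 6]{Sz98}, in the Brownian setting. This special case of Theorem~\ref{thm:main} answers the uniqueness question recalled in~\cite[Section 1.3]{PS22} for $d=1$. For $d\ge2$ it gives the one-island property for soft obstacles, a case left aside in~\cite{DX20}. For hard Bernoulli obstacles, the papers~\cite{DX20,DFSX21} also show that the island is asymptotically a Euclidean ball. We make no claim about shape, and we do not treat $\beta=\infty$.

\item {\bf (Almost sure version)} Apply Markov's inequality to the proportion of exceptional times in each dyadic block, and then the Borel--Cantelli lemma. This shows that, almost surely, (i)--(iii) hold for all $n$ outside a set of density zero.

\item {\bf (Heuristics)} The environment outside a box $U$ fixes a critical level $E_U$, which $\gL_U$ has to exceed for $U$ to attract the walk. Suppose that $\gL_U$ is not much below $E_U$. Removing one obstacle then makes the walk spend a large part of its time in $U$. Since time is limited, there are only $(\log n)^C$ such contenders on average. Next, suppose that $\gL_U$ is extremely close to $E_U$. Adding one obstacle at a suitable distance from the island moves $\gL_U$ by any prescribed order of magnitude. Hence ties are much rarer than contenders, and typically there are none.

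\item {\bf (Earlier ideas used in the proof)} Sorting paths by the best island they visit is analogous to the decomposition along record gaps in~\cite{PS20,PS22} and to the path expansion in~\cite{BKS18}. Loop erasure is used to bound travel times in~\cite{DX19}, and removal of obstacles is used to raise eigenvalues in~\cite{DFSX21}. Lemma~\ref{lem:agmon} combines Neumann bracketing~\cite{Si85} with Agmon's method~\cite{Ag82}. Wegner estimates for independent two-valued potentials are central in~\cite{BoK05,DS20}. From Imbrie~\cite{Im21} we borrow the idea of splitting close eigenvalues through a site whose influence has a chosen size. From Sznitman~\cite{Sz23} we borrow the idea of comparing one spectral window with many disjoint ones, which he does by dilating a Poisson cloud. Without independence, the difficulty is to choose the modified site so that few environments have the same image. This is the purpose of Lemma~\ref{lem:insert}(c) and of Step~3 in the proof of Proposition~\ref{pr:wegner}.
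\end{enumerate}

\subsection{Organisation of the paper}
Section~\ref{sec:good} defines a set $\good_n$ of environments. In Section~\ref{sec:hit} we show that, in these environments, the walk quickly reaches a nearly optimal island. Section~\ref{sec:res} contains the main probabilistic argument and shows that $\good_n$ is likely. Uniqueness of the island is proved in Section~\ref{sec:loc}, and the theorems in Section~\ref{sec:proof}. Routine estimates are gathered in two appendices.

\subsection{Reminder on transfer matrices}
For a finite set $D$, let $\gL_1(D)\ge\gL_2(D)\ge\dots$ be the eigenvalues of~\eqref{eq:eig} with $D$ in place of $U$. Let $f_1,f_2,\dots$ be eigenfunctions, orthonormal for $\langle\cdot,W\cdot\rangle$. The eigenvalues are the min-max values of $\langle f,Pf\rangle/\|f\|_W^2$. They lie in $[-1,1]$, and the positive ones decrease when obstacles are added. Multiplying an eigenfunction by $-1$ on the odd sites changes the sign of its eigenvalue. We have $\sum_if_i(y)^2=1/W(y)\le1$ for $y\in D$. The total weight of the paths of length $k$ from $x$ to $y$ inside $D$ is
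\begin{equation}\label{eq:spec}
Z_k^D(x,y)=W(x)\sum_i\gL_i(D)^kf_i(x)f_i(y),
\end{equation}
which is at most $C\gL_1(D)^k$.

If $U$ is a box, then~\eqref{eq:eig} gives $f_U(x)\ge(2de^\beta)^{-1}f_U(y)$ for neighbours $x,y\in U$. Hence, for $x\in U$,
\begin{equation}\label{eq:stay}
\sum_yZ_k^U(x,y)\ge\gL_U^k\,\frac{W(x)f_U(x)}{\max Wf_U}\ge e^{-C\diam U}\gL_U^k .
\end{equation}
By the Markov property, in every environment and for all $s\le n$,
\begin{equation}\label{eq:low}
Z_n\ge e^{-C\diam U}\,\gL_U^{\,n-s}\sum_{x\in U}Z_s(0,x).
\end{equation}

\section{Good obstacle environments}\label{sec:good}

\noindent{\it Clearings.} Partition $\Z^d$ into cubic \emph{cells} of side $\ell=\lceil\delta L^{1/d}\rceil$, where $\delta\in(0,\frac12)$ is chosen in Lemma~\ref{lem:prob}. A \emph{clearing} is a cell with fewer than $p\ell^d/2$ obstacles. Let $\cC$ be the union of the clearings.

\begin{lemma}\label{lem:agmon}
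There is $c_0=c_0(d,\beta,p)\in(0,\frac18)$ such that, with $\eps=c_0\ell^{-2}$, the following holds for every environment and every finite set $D$.
\begin{enumerate}
\item[(a)] If $D$ meets at most $k$ clearings, then $\gL_{k+1}(D)\le1-8\eps$.
\item[(b)] Let $q:\Z^d\to[0,\eps]$ and $\gL\ge1-2\eps$. If $f\ne0$ vanishes outside $D$ and satisfies $Pf=\gL We^{-q}f$ in $D$, then $D$ meets $\cC$ and
\[
\big\|e^{\sqrt\eps\,\dist(\cdot,\,\cC\cap D)}f\big\|_W\le2\|f\|_W .
\]
\end{enumerate}
\end{lemma}

Given $\alpha\in(0,\frac14)$ and an integer $k_0$, let $\cG_n$ be the event that no ball of radius $n^\alpha$ centred in $\bbB_{2n}$ meets more than $k_0$ clearings. This event is preserved when obstacles are added.

\begin{lemma}\label{lem:prob}
The constants $\delta,\alpha,k_0$ can be chosen so that
\[
\bbP(\cG_n^c)\le n^{-2d}\qquad\text{and}\qquad\bbP\big(Z_n<e^{-\kappa\eps n/10}\big)\le e^{-n^{1/5}}.
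\]
\end{lemma}

These lemmas are proved in Appendices~\ref{app:spec} and~\ref{app:prob}. From now on $\delta,\alpha,k_0$ are fixed. Note that $cL^{-2}\le\eps\le CL^{-2/d}$.

\medskip
\noindent{\it Islands.} Let $R=\lfloor L^4\rfloor$ and suppose that $\cG_n$ holds. Start from the $R$-neighbourhoods of the clearings that meet $\bbB_n$. As long as two of these boxes are at distance at most one, replace them by the smallest box containing both. The final boxes are the \emph{islands}, and the complement $\cF$ of their union is the \emph{forest}.

A box built from $j$ clearings has sides at most $3jR$. On $\cG_n$ we always have $j\le k_0$, since the first box violating this bound would have $j\le2k_0$ and would fit in a ball of radius $n^\alpha$. Thus islands have sides at most $3k_0R$, and a ball of radius $n^\alpha/2$ centred in $\bbB_n$ meets at most $k_0$ of them. Every island belongs to the deterministic family
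\begin{equation}
\cU_n=\{\text{boxes that meet }\bbB_n\text{ and have all their sides in }[L^4,L^8]\}.
\end{equation}
Each site lies in at most $L^{16d}$ boxes of $\cU_n$.

\begin{lemma}\label{lem:paths}
On $\cG_n$, the following holds.
\begin{enumerate}
\item[(a)] Let $D\subseteq\bbB_n$, $q:\Z^d\to[0,\eps]$ and $\gL\ge1-2\eps$. Suppose that $\gL_U\max_Ue^{q}\le\gL$ for every island $U$ that meets $D$. Then, for $x\in D$ and $k\le n$,
\begin{equation}\label{eq:up}
\sum_\gamma w(\gamma)\,e^{q(\gamma_1)+\dots+q(\gamma_k)}\le Cn^d\gL^k,
\end{equation}
where the sum runs over the paths of length $k$ that start at $x$ and stay in $D$.
\item[(b)] Every $U\in\cU_n$ contains an obstacle $x$ with $f_U(x)^2\ge L^{-37d}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:spec}.

\medskip
\noindent{\it Critical levels.} Let $U\in\cU_n$, and let $\bar\go_U$ be the environment obtained from $\go$ by filling $U$ with obstacles. Let $\bar Z_U\le Z_n$ be the survival probability up to time $n$ in $\bar\go_U$. Let $A_U(s)$ be the total weight, in $\bar\go_U$, of the paths of length $s$ from the origin whose first visit to $U$ occurs at time $s$. Set
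\begin{equation}
F_U(\gL)=\max_{s\le n/2}A_U(s)\gL^{n-s},\qquad\gL>0 .
\end{equation}
The \emph{critical level} of $U$ is
\begin{equation}
E_U=\inf\{\gL\ge1-\eps:\ F_U(\gL)\ge\bar Z_U\}\qquad(\inf\emptyset=\infty).
\end{equation}
The essential point is that \emph{$E_U$ depends only on the environment outside $U$}. The function $\gL^{-n/2}F_U(\gL)$ is continuous and nondecreasing, and $\gL_U\le1$. Hence, for $t\in(0,1]$,
\begin{align}
\gL_U\ge E_U+t\quad&\Longrightarrow\quad Z_n\ge e^{tn/4-C\diam U}\bar Z_U,\label{eq:win}\\
1-\eps\le\gL_U\le E_U-t\quad&\Longrightarrow\quad F_U(\gL_U)\le e^{-tn/4}Z_n,\label{eq:lose}
\end{align}
where we also used~\eqref{eq:low} in the first line.

\medskip
\noindent{\it Definition of a good environment.} Set
\begin{equation}
\eta=\exp(-L^{a/3}),\qquad\eta_*=L^{-40d}.
\end{equation}
A box $U\in\cU_n$ is called
\begin{itemize}
\item a \emph{loser} if $\gL_U<E_U-\eta$;
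\item a \emph{winner} if $\gL_U>E_U+\eta$ and $\gL_1(U)-\gL_2(U)>\eta$;
\item \emph{resonant} if it is neither a loser nor a winner.
\end{itemize}
We define
\begin{equation}
\good_n=\cG_n\cap\{Z_n\ge e^{-\kappa\eps n/10}\}\cap\{\text{no box of }\cU_n\text{ is resonant}\}.
\end{equation}

\begin{proposition}\label{pr:good}
We have $\bbP(\good_n)\ge1-\exp(-L^c)$.
\end{proposition}

This is proved in Section~\ref{sec:res}.

\section{Hitting time of a nearly optimal island}\label{sec:hit}

In this section $\go\in\good_n$. A family of paths of length $n$ from the origin is \emph{negligible} if its total weight is at most $e^{-cL^2}Z_n$. A union of $n^C$ such families, with a common constant $c$, is again negligible.

Order the islands by decreasing value of $\gL_U$, breaking ties by a fixed rule. The \emph{best island} $U_*$ of a path is the first one, for this order, among those that it visits. We write $\gL_*=\gL_{U_*}$, and we call $\Delta(U)=\log(\gL_*/\gL_U)\ge0$ the \emph{deficit} of a visited island $U$.

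\begin{proposition}\label{pr:hit}
Outside a negligible family, every path has the following properties.
\begin{enumerate}
\item[(a)] It has a best island, and $\gL_*\ge1-\eps/2$.
\item[(b)] It enters an island with deficit at most $n^{-1/2}$ by time $\kappa n/2$.
\item[(c)] After entering $U_*$, it stays within distance $L^{15/2}$ of $U_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Step 1. Two rough bounds.} By~\eqref{eq:up} with $q=0$, the paths that avoid all islands with $\gL_U\ge1-\eps/2$ have total weight at most $Cn^d(1-\eps/2)^n$. By~\eqref{eq:up} with $q=\eps\ind_\cF$ and $\gL=1$, the paths with at least $\kappa n/4$ steps in the forest have total weight at most $Cn^de^{-\kappa\eps n/4}$. Both families are negligible, since $Z_n\ge e^{-\kappa\eps n/10}$. In particular, (a) holds.

In the next two steps we fix the best island $U_*$, with $\gL_*\ge1-\eps/2$, and a visited island $U$. We apply~\eqref{eq:up} with $\gL=\gL_*$, the set $D$ being $\bbB_n$ minus the islands that precede $U_*$.

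\smallskip
{\it Step 2. Time in the forest after a visit to $U$.} We claim that the paths making more than
\begin{equation}\label{eq:forest}
\eps^{-1}\big(n\Delta(U)+RL\big)
\end{equation}
steps in $\cF$ after first entering $U$ are negligible. Cut the path at this entrance, and apply~\eqref{eq:up} with $q=\eps\ind_\cF$ to the second part. The total weight is at most
\[
\sum_{s\le n}\sum_{x\in U}Z_s(0,x)\,Cn^d\gL_*^{n-s}e^{-n\Delta(U)-RL}
\le n^Ce^{-RL}\max_{s\le n}\gL_U^{n-s}\sum_{x\in U}Z_s(0,x).
\]
By~\eqref{eq:low}, this is at most $n^Ce^{CR-RL}Z_n$, and the claim follows.

\smallskip
{\it Step 3. Time at a site of $U$.} Suppose that $\Delta(U)>0$. Let $y\in U$ and $q_0=\min(\Delta(U),\eps)$. We claim that the paths visiting $y$ more than
\begin{equation}\label{eq:loc}
1+RL/q_0
\end{equation}
times before entering $U_*$ are negligible. Cut such a path at the first and at the last of these visits, and at its entrance in $U_*$.

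The second part is a loop at $y$. If its length is $u$, then~\eqref{eq:up} with $q=q_0\ind_{\{y\}}$ bounds its total weight by $Cn^de^{-RL}\gL_*^u$. The fourth part, if its length is $v$, has total weight at most $Cn^d\gL_*^v$. The first and third parts concatenate into a path of length $s=n-u-v$ from $0$ to $U_*$. This path visits $y$ exactly once, so it determines both parts. The total weight is therefore at most
\[
n^Ce^{-RL}\max_{s\le n}\gL_*^{n-s}\sum_{x\in U_*}Z_s(0,x)\le n^Ce^{CR-RL}Z_n ,
\]
by~\eqref{eq:low} again.

\smallskip
{\it Step 4. Conclusion.} Discard the above families, for all choices of $U_*$, $U$ and $y$, and consider a remaining path. A portion of it that moves by a distance $\rho\le n^\alpha/2$ visits a site at each intermediate distance from its starting point. It thus makes at least $\rho-CR$ steps in the forest. Since $RL/\eps\le CL^7$, property (c) follows from~\eqref{eq:forest} with $U=U_*$.

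Next, cut a portion of the path each time that it has moved by $\lfloor n^\alpha/2\rfloor$ since the previous cut. Each piece meets at most $k_0$ islands, and each complete piece makes at least $n^\alpha/4$ steps in the forest. So a portion with at most $N$ steps in the forest meets at most $k_0(1+4Nn^{-\alpha})$ islands.

Let $t\in[n^{-1/2},1]$. We apply this to the portion that follows the first visit to an island with deficit at most $t$. By~\eqref{eq:forest}, the number of visited islands with deficit at most $t$ is at most $L^C(1+tn^{1-\alpha})$. By~\eqref{eq:loc}, the time spent before entering $U_*$ in islands with deficit in $(t/2,t]$ is then at most
\[
L^C(1+tn^{1-\alpha})/t\le L^C(n^{1/2}+n^{1-\alpha}).
\]
The same bound holds for the islands with deficit larger than one, since the whole path meets at most $Cn^{1-\alpha}$ islands. Summing over dyadic values of $t$, the time spent before entering $U_*$ in islands with deficit larger than $n^{-1/2}$ is $o(n)$. The time spent in the forest is at most $\kappa n/4$, and $U_*$ has deficit zero. This proves (b).
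\end{proof}

\section{A relative Wegner estimate}\label{sec:res}

We call $U\in\cU_n$ a \emph{contender} if $\gL_U\ge E_U-\eta_*$. We first bound the expected number of contenders. We then show that a box is much less likely to be resonant than to be a contender.

\subsection{The number of contenders}

\begin{proposition}\label{pr:count}
We have $\sum_{U\in\cU_n}\bbP(U\text{ is a contender})\le L^{65d}$.
\end{proposition}

\begin{proof}
Call $U$ \emph{dominant} if $\gL_U\ge E_U+\eta_*$. In that case~\eqref{eq:win} gives $Z_n\ge e^{\eta_*n/5}\bar Z_U$. On the other hand, by Jensen's inequality,
\[
\frac{\bar Z_U}{Z_n}\ge\exp\Big(-\beta\sum_{k=1}^n\mu_n(S_k\in U)\Big).
\]
So the walk spends an expected time at least $\eta_*n/(5\beta)$ in each dominant box. Since each site lies in at most $L^{16d}$ boxes, there are at most $CL^{56d}$ dominant boxes in \emph{every} environment.

Suppose now that $\cG_n$ holds and that $U$ is a contender. Remove the obstacle $x$ given by Lemma~\ref{lem:paths}(b). This does not change $E_U$. Using $f_U$ as a test function, the new principal eigenvalue is at least
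\[
\frac{\gL_U}{1-bf_U(x)^2}\ge\gL_U+2\eta_* ,
\]
so $U$ becomes dominant. By~\eqref{eq:flip} and a sum over $x$,
\[
\bbP(\cG_n,\ U\text{ is a contender})\le p^{-1}|U|\,\bbP(U\text{ is dominant}).
\]
We sum over $U$, and use $|U|\le L^{8d}$, $|\cU_n|\le Cn^dL^{16d}$ and $\bbP(\cG_n^c)\le n^{-2d}$.
\end{proof}

\subsection{Adding one obstacle}
Fix a box $U$ and write $\gL_i=\gL_i(U)$. Let $m\ge1$, $g\in(0,1]$ and $\zeta\in(0,g/4]$. We consider an environment in which the top $m$ eigenvalues form a cluster:
\begin{equation}\label{eq:cluster}
\gL_1\ge\tfrac12,\qquad\gL_1-\gL_m\le\zeta/2,\qquad0<\gL_{m+1}\le\gL_1-g/2 .
\end{equation}
The influence of a site $y\in U$ on this cluster is measured by
\begin{equation}\label{eq:Pi}
\Pi(y)=\sum_{i\le m}f_i(y)^2\in(0,1],\qquad\widetilde\Pi(y)=\Pi(y)+(\zeta/g)^2 .
\end{equation}

\begin{lemma}\label{lem:insert}
Assume~\eqref{eq:cluster}. Let $x\in U$ be a vacant site with $b\Pi(x)\le\zeta/2$, and use primes for the quantities attached to $\go^x$.
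\begin{enumerate}
\item[(a)] We have $\gL_i'\le\gL_i$ for $i\le m+1$, and $\gL_i'\ge\gL_i-b\Pi(x)$ for $i\le m$. Moreover,
\[
\gL_1'\ge\gL_2\qquad\text{and}\qquad\gL_m'\le\gL_1-cg\,\Pi(x).
\]
\item[(b)] For neighbours $y,y'\in U$, we have $\widetilde\Pi(y)\le C\,\widetilde\Pi(y')$. This does not require the existence of $x$.
\item[(c)] For every $y\in U$, we have $cg^2\,\widetilde\Pi(y)\le\widetilde\Pi'(y)\le C\,\widetilde\Pi(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Adding the obstacle increases $\|f\|_W^2$ by $bf(x)^2$, which gives the first inequality. On the span of $f_1,\dots,f_m$ we have $f(x)^2\le\Pi(x)\|f\|_W^2$, which gives the second one. The third one holds because the span of $f_1$ and $f_2$ contains a nonzero function that vanishes at $x$.

For the last one, let $v=\Pi(x)^{-1/2}\sum_{i\le m}f_i(x)f_i$, so that $\|v\|_W=1$ and $v(x)=\Pi(x)^{1/2}$. The functions $f=tv+u$, with $t$ real and $u$ in the span of $(f_i)_{i>m}$, form a subspace of codimension $m-1$. By the min-max principle, it suffices to bound their new Rayleigh quotient. When $\|f\|_W=1$, this quotient is at most
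\[
\frac{\gL_1-\frac g2\|u\|_W^2}{1+bf(x)^2}.
\]
If $\|u\|_W\ge\frac13\Pi(x)^{1/2}$, it is at most $\gL_1-g\Pi(x)/18$. Otherwise $|t|\ge\frac56$ and $|u(x)|\le\frac13\Pi(x)^{1/2}$. Then $f(x)^2\ge\Pi(x)/4$, and the quotient is at most $\gL_1-c\Pi(x)$.

\smallskip
(b) The functions $f_2,\dots,f_m$ change sign, so we compare $\Pi$ with a quantity built from a positive kernel. Let $z=\gL_1+\zeta$, and let $G$ be the inverse of $zW-P$ on $U$. With $P$ restricted to $U$,
\begin{equation}\label{eq:G}
G=\sum_i\frac{f_i\otimes f_i}{z-\gL_i}=\sum_{k\ge0}z^{-k-1}(W^{-1}P)^kW^{-1},
\end{equation}
so $G$ has nonnegative entries. Set
\[
h(y)=\zeta^2\sum_{u\in U}G(y,u)^2W(u)=\sum_i\frac{\zeta^2f_i(y)^2}{(z-\gL_i)^2}.
\]
We have $z-\gL_i\in[\zeta,2\zeta]$ for $i\le m$, and $z-\gL_i\ge g/2$ for $i>m$. Therefore
\begin{equation}\label{eq:h}
\tfrac14\widetilde\Pi\le h+(\zeta/g)^2\le5\widetilde\Pi .
\end{equation}
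For neighbours $y,y'\in U$, the equation for $G$ gives $zW(y')G(y',u)\ge G(y,u)/(2d)$. Hence $h(y)\le Ch(y')$, and (b) follows from~\eqref{eq:h}.

\smallskip
(c) Define $G'$ and $h'$ with the same number $z$. By (a), the same bounds on $z-\gL_i'$ hold, so~\eqref{eq:h} also holds with primes. The rank-one resolvent formula reads
\[
G'(y,u)=G(y,u)-\frac{zb\,G(y,x)G(x,u)}{1+zb\,G(x,x)} .
\]
Decompose the paths in~\eqref{eq:G} at their first visit to $x$. This shows that the paths through $x$ contribute $G(y,x)G(x,u)/G(x,x)$ to $G(y,u)$, so this ratio is at most $G(y,u)$. Consequently
\[
\frac{G(y,u)}{1+zb\,G(x,x)}\le G'(y,u)\le G(y,u).
\]
Finally, $G(x,x)\le\Pi(x)/\zeta+2/g\le C/g$. Thus $cg^2h\le h'\le Ch$, and we conclude with~\eqref{eq:h}.
\end{proof}

\subsection{Resonances are rare among contenders}

\begin{proposition}\label{pr:wegner}
For every $U\in\cU_n$,
\[
\bbP(\cG_n,\ U\text{ is resonant})\le\exp(-L^c)\,\bbP(U\text{ is a contender}).
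\]
\end{proposition}

\begin{proof}
We condition on the environment outside $U$, and keep the notation $\bbP$ for the conditional law. The level $E=E_U\ge1-\eps$ is now a constant, which we may assume finite. Let $\mathcal K$ be the event that $U$ is a contender. We use the scales
\[
\theta_k=\theta_0^{(d+5)^k},\quad0\le k\le k_0+1,\qquad\text{with $\theta_0$ chosen so that }\theta_{k_0+1}=L^{a/3}.
\]
Thus $\theta_0$ is a positive power of $L$, and $\eta=\exp(-\theta_{k_0+1})$.

\smallskip
{\it Step 1. There is room for new obstacles.} Let $r=\lceil\theta_0\rceil$, and let $\mathcal J$ be the event that some cube of side $r$ in $U$ is filled with obstacles. The event $\mathcal K$ is preserved when obstacles of $U$ are removed. Condition on the environment outside a cube $Q\subseteq U$. If $\mathcal K$ holds when $Q$ is filled, then it holds for every pattern on $Q$. Hence $\bbP(\mathcal K,\ Q\text{ is filled})\le(1-p)^{|Q|}\bbP(\mathcal K)$, and a union bound gives
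\begin{equation}\label{eq:jam}
\bbP(\mathcal K\cap\mathcal J)\le e^{-c\theta_0}\,\bbP(\mathcal K).
\end{equation}

\smallskip
{\it Step 2. Isolating a cluster.} For $m\ge1$, define the \emph{spread}
\[
\sigma_m=|\gL_1-E|\quad\text{if }m=1,\qquad\sigma_m=\gL_1-\gL_m\quad\text{if }m\ge2 .
\]
Fix $k\in\{0,\dots,k_0\}$ and $m\in\{1,\dots,k_0\}$. Set
\[
\theta=\theta_k,\qquad g=e^{-\theta},\qquad J=\lceil\theta^{d+2}\rceil,\qquad\eta_j=\exp(-\theta_{k+1}+j\theta^2)\quad(0\le j\le J).
\]
Note that $\eta_J\le\exp(-\theta_{k+1}/2)$. Consider the events
\[
\mathcal A_j=\cG_n\cap\big\{\gL_1\ge E-\eta_j,\ \ \sigma_m\le\eta_j,\ \ \gL_1-\gL_{m+1}\ge g-\eta_j\big\}.
\]
They increase with $j$, and they are contained in $\mathcal K$.

Suppose that $\cG_n$ holds and that $U$ is resonant. This means that $\gL_1\ge E-\eta$ and $\min(\sigma_1,\sigma_2)\le\eta$. By Lemma~\ref{lem:agmon}(a), $\gL_1-\gL_i>e^{-\theta_0}$ for $i>k_0$. So one of the $k_0+1$ disjoint intervals $(e^{-\theta_{k+1}},e^{-\theta_k})$ contains no difference $\gL_1-\gL_i$. For this $k$, let $m\le k_0$ be the number of eigenvalues within $e^{-\theta_{k+1}}$ of $\gL_1$. If $m=1$, then $\sigma_2>\eta$, and hence $\sigma_1\le\eta$. In all cases $\mathcal A_0$ holds for this pair $(k,m)$. It therefore suffices to prove, for each pair, that
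\begin{equation}\label{eq:goal}
\bbP(\mathcal A_0)\le e^{-c\theta_0}\,\bbP(\mathcal K).
\end{equation}

\smallskip
{\it Step 3. Choosing a site.} Fix $j<J$, and set $\zeta=\eta_{j+1}$ and $\pi=\sqrt{\eta_j\eta_{j+1}}$. For $\go\in\mathcal A_{j+1}$, define $\widetilde\Pi$ by~\eqref{eq:Pi}, and set
\[
\psi_\go(y)=\big|\log(\widetilde\Pi(y)/\pi)\big|,\qquad N_i(\go)=\{y\in U:\psi_\go(y)\le iC_1\theta\},
\]
where $C_1\ge3$ is a large constant.

Let $\go\in\mathcal A_j\setminus\mathcal J$. Then~\eqref{eq:cluster} holds. Indeed, the number of positive eigenvalues does not depend on $\go$, by Sylvester's law of inertia, and it exceeds $k_0+1$ for large $n$. Also $(\zeta/g)^2\le\eta_j$.

We first check that the value $\pi$ is nearly attained by $\widetilde\Pi$. On the one hand, $\max\Pi\ge c/|U|\ge\pi$. On the other hand, $U$ meets at most $k_0$ clearings, so it contains a site at distance $cL^4$ from them. Since $\gL_m\ge1-2\eps$, Lemma~\ref{lem:agmon}(b) shows that $\widetilde\Pi\le e^{-L^2}+\eta_j\le\pi$ at this site. By Lemma~\ref{lem:insert}(b), $\log\widetilde\Pi$ is $C$-Lipschitz on $U$. Hence $\min\psi_\go\le C$, and $N_1(\go)\ne\emptyset$.

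Since $|U|\le L^{8d}$, there is an index $i=i(\go)\in[1,C\log L]$ such that
\begin{equation}\label{eq:doubling}
|N_{i+3}(\go)|\le2|N_i(\go)| .
\end{equation}
Let $X(\go)$ be the set of vacant sites of $N_{i+1}(\go)$. As $\go\notin\mathcal J$, each site of $N_i(\go)$ is within distance $r\le2\theta$ of a vacant site of $U$. For $C_1$ large, this vacant site lies in $N_{i+1}(\go)$, by the Lipschitz bound. Therefore
\begin{equation}\label{eq:X}
|X(\go)|\ge(2r+1)^{-d}\,|N_i(\go)| .
\end{equation}

\smallskip
{\it Step 4. Effect of the new obstacle.} Let $x\in X(\go)$. Then $\psi_\go(x)\le C\theta\log L\le\theta^2/4$, so that
\[
\tfrac12e^{\theta^2/4}\eta_j\le\Pi(x)\le e^{-\theta^2/4}\eta_{j+1}.
\]
In particular, Lemma~\ref{lem:insert} applies. By part (a), none of $\gL_1,\dots,\gL_m$ decreases by more than $b\Pi(x)\le\eta_{j+1}-\eta_j$, and none of $\gL_1,\dots,\gL_{m+1}$ increases. Since $\cG_n$ is preserved, $\go^x\in\mathcal A_{j+1}$.

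Part (a) also shows that the new spread is at least $cg\Pi(x)-\eta_j$. For $m=1$ this follows from $\gL_1\le E+\eta_j$, and for $m\ge2$ from $\gL_1'\ge\gL_2\ge\gL_1-\eta_j$. As $cg\Pi(x)>2\eta_j$, we obtain
\begin{equation}\label{eq:image}
\go^x\in\mathcal A_{j+1}\setminus\mathcal A_j .
\end{equation}

By part (c), $|\psi_{\go^x}-\psi_\go|\le3\theta$ on $U$. Hence $x\in N_{i+2}(\go^x)\subseteq N_{i+3}(\go)$. With~\eqref{eq:doubling} and~\eqref{eq:X}, this gives
\begin{equation}\label{eq:mult}
\frac1{|X(\go)|}\le\frac{2(2r+1)^d}{|N_{i+2}(\go^x)|}.
\end{equation}

\smallskip
{\it Step 5. Counting and iteration.} The map $(\go,x)\mapsto(\go^x,x)$ is injective. By~\eqref{eq:flip}, \eqref{eq:image} and~\eqref{eq:mult},
\begin{align*}
\bbP(\mathcal A_j\setminus\mathcal J)&=\sum_{\go\in\mathcal A_j\setminus\mathcal J}\ \sum_{x\in X(\go)}\frac{\bbP(\go)}{|X(\go)|}\\
&\le p^{-1}\sum_{\go'\in\mathcal A_{j+1}\setminus\mathcal A_j}\bbP(\go')\sum_{i\le C\log L}\ \sum_{x\in N_{i+2}(\go')}\frac{2(2r+1)^d}{|N_{i+2}(\go')|}\\
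&\le M\,\big(\bbP(\mathcal A_{j+1})-\bbP(\mathcal A_j)\big),\qquad\text{with }M=\theta^{d+1}.
\end{align*}
Write $\phi=\bbP(\mathcal K\cap\mathcal J)$. Since $\bbP(\mathcal A_j)\le\bbP(\mathcal A_j\setminus\mathcal J)+\phi$, we get
\[
\bbP(\mathcal A_j)-\phi\le\frac M{M+1}\,\big(\bbP(\mathcal A_{j+1})-\phi\big).
\]
We iterate this from $j=0$ to $j=J-1$. As $J\ge\theta M$, we find $\bbP(\mathcal A_0)\le\phi+e^{-\theta/2}\,\bbP(\mathcal K)$. Together with~\eqref{eq:jam}, this is~\eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:good}]
Sum the bound of Proposition~\ref{pr:wegner} over $U\in\cU_n$. Then use Proposition~\ref{pr:count} and Lemma~\ref{lem:prob}.
\end{proof}

\section{Localization in the optimal island}\label{sec:loc}

In this section $\go\in\good_n$.

\subsection{Uniqueness}

\begin{proposition}\label{pr:unique}
Exactly one island $U_n$ is a winner. Outside a negligible family, every path has best island $U_n$, enters it by time $\kappa n/2$, and then stays in the box
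\[
B_n=\{y:\dist(y,U_n)\le L^{15/2}\}.
\]
Moreover, $\gL_{U_n}\ge1-\eps/2$, $Z_n\le n^C\gL_{U_n}^n$, and $\gL_1(B_n)-\gL_2(B_n)>\eta$.
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:hit}(a), we only consider paths with $\gL_*\ge1-\eps/2$.

\smallskip
{\it Step 1. The walk enters a winner.} Let $U$ be an island. Consider the paths that enter $U$ by time $n/2$ and for which $\Delta(U)\le n^{-1/2}$. If there are any, then $\gL_U\ge1-\eps$. Cutting at the entrance in $U$ and using~\eqref{eq:up}, their total weight is at most
\[
n^Ce^{\sqrt n}F_U(\gL_U).
\]
If $U$ is a loser, this is negligible by~\eqref{eq:lose}, since $\eta n=n^{1-o(1)}$. No box is resonant. So, by Proposition~\ref{pr:hit}(b), all paths outside a negligible family enter a winning island by time $\kappa n/2$.

\smallskip
{\it Step 2. A winner is the best island.} Let $U$ and $U_*$ be distinct islands. We claim that the paths with best island $U_*$ have total weight at most
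\begin{equation}\label{eq:surgery}
n^Ce^{CR}\bar Z_U .
\end{equation}
Let $s_0$ be the entrance time in $U_*$. The part of the path after $s_0$ has total weight at most $Cn^d\gL_*^{n-s_0}$.

Suppose that the path visits $U$ before $s_0$. Let $y$ and $y'$ be the positions of the first and last such visits, and let $u$ be the time between them. The portion between these visits has total weight at most $Cn^d\gL_*^u$. Replace it by a fixed shortest path from $y$ to $y'$ inside $U$, whose length is $u'\le\min(u,CR)$. We obtain a path from $0$ to $U_*$ of length $s=s_0-u+u'$. Its weight in $\bar\go_U$ is at least $e^{-CR}$ times the product of the weights of the two portions that we kept. Given $(y,y',u,s_0)$, it determines these portions. If the path does not visit $U$ before $s_0$, we change nothing and set $u=u'=0$.

In both cases $\gL_*^{u+n-s_0}\le\gL_*^{n-s}$. Filling $U$ does not affect $\gL_*$, so~\eqref{eq:surgery} follows from~\eqref{eq:low} applied to $U_*$ in the environment $\bar\go_U$.

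If $U$ is a winner, then~\eqref{eq:surgery} is negligible by~\eqref{eq:win}. Thus $U$ is the best island of all paths outside a negligible family. This can be true of only one island, and Step~1 shows that a winning island exists. Call it $U_n$. The confinement and the bound on $\gL_{U_n}$ follow from Proposition~\ref{pr:hit}. The bound on $Z_n$ follows from~\eqref{eq:up}.

\smallskip
{\it Step 3. The spectral gap.} The box $B_n$ belongs to $\cU_n$, and $\gL_{B_n}\ge\gL_{U_n}$. Paths carrying at least half of the total weight have best island $U_n$ and enter $B_n$ by time $n/2$. Cutting them at this entrance and using~\eqref{eq:up}, we get $Z_n\le n^CF_{B_n}(\gL_{B_n})$. By~\eqref{eq:lose}, $B_n$ is not a loser. It is therefore a winner, which gives the gap.
\end{proof}

\subsection{The principal eigenfunction}
Write $f=f_{B_n}$ and $\gL_i=\gL_i(B_n)$, and let $z_n$ be a site where $f$ is maximal.

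\begin{lemma}\label{lem:eigf}
We have $\max f^2\le C/L$. Moreover, $f(y)\le\exp(-cL^{2a/3})$ whenever $|y-z_n|>L^{1/d+a}$.
\end{lemma}

\begin{proof}
Apply~\eqref{eq:spec} with $k=2\ell^2$. We get
\[
\gL_1^kf(y)^2\le Z_k^{B_n}(y,y)\le P^k(y,y)\le C\ell^{-d}.
\]
Since $\gL_1\ge1-\eps$, we have $\gL_1^k\ge c$, and the first bound follows.

Let $\rho=\ell L^{2a/3}$. The sites of $B_n$ within distance $\rho$ of $\cC\cap B_n$ form at most $k_0$ connected components $V_1,V_2,\dots$, each of diameter at most $C\rho$. By Lemma~\ref{lem:agmon}(b), the norm of $f$ outside these components is at most $\xi:=2e^{-\sqrt\eps\rho}\le\exp(-cL^{2a/3})$.

Distinct components are not adjacent. So the functions $u_i=f\ind_{V_i}$ are orthogonal for both forms $\langle\cdot,P\cdot\rangle$ and $\langle\cdot,W\cdot\rangle$. The eigenvalue equation gives
\[
\langle u_i,Pu_i\rangle\ge\gL_1\|u_i\|_W^2-\xi\|u_i\|_W .
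\]
If two of these functions had $\|u_i\|_W\ge\sqrt\xi$, the min-max principle would give $\gL_2\ge\gL_1-\sqrt\xi$. This is impossible, since $\gL_1-\gL_2>\eta=\exp(-L^{a/3})$. Hence $f\le\sqrt\xi$ outside a single component. This component contains $z_n$, because $\max f^2\ge c/|B_n|$. Its diameter is at most $C\rho\le L^{1/d+a}$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:far}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{pr:good}, we may assume that $\go\in\good_n$. We take $B_n$, $f$ and $z_n$ as in Section~\ref{sec:loc}. Let $\mathcal E$ be the event that the walk enters $U_n$ by time $\kappa n/2$ and then stays in $B_n$. By Proposition~\ref{pr:unique}, $\mu_n(\mathcal E)\ge1-e^{-cL^2}$. This proves (i).

Condition on $\mathcal E$, and on the time $s$ and the position $x$ of the entrance in $U_n$. For $k\in[\kappa n,n]$, the law of $S_k$ is then proportional to
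\[
Z_{k-s}^{B_n}(x,y)\,v_{n-k}(y),\qquad\text{where }v_j(y)=\sum_{y'}Z_j^{B_n}(y,y').
\]
We have $\min_{B_n}f\ge e^{-CL^8}$, $\gL_1-\gL_2>\eta$ and $(k-s)\eta\ge\sqrt n$. So in~\eqref{eq:spec} only the eigenvalues $\pm\gL_1$ matter. For $y\in B_n$ with the parity of $k$, we obtain
\[
Z_{k-s}^{B_n}(x,y)=2\gL_1^{k-s}\,W(x)f(x)f(y)\,\big(1+O(e^{-n^{1/3}})\big).
\]
The left-hand side vanishes for the other parity. Taking $k=n$ proves the first claim in (iii).

Each parity class carries half of $\|f\|_W^2$, since $f$ is orthogonal to the eigenfunction of $-\gL_1$. The sum of $f$ over a parity class is therefore at least $c/\max f$. Hence $\mu_n(S_n=y)\le C\max f^2+1/n$, and Lemma~\ref{lem:eigf} completes the proof of (iii).

For (ii), the bounds~\eqref{eq:spec} and~\eqref{eq:stay} give
\[
c\,\gL_1^jf(y)\le v_j(y)\le C|B_n|\gL_1^j .
\]
Thus $\mu_n(S_k=y\mid\mathcal E)\le C|B_n|f(y)$. We sum this over $|y-z_n|>L^{1/d+a}$ and use Lemma~\ref{lem:eigf}.
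\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:far}]
If the island were close to the starting point, there would be too many contenders. Let $r=\lceil nL^{-110d}\rceil$ and $\rho=c_1\eta_*n$, with $c_1$ a small constant. For $x\in10r\Z^d$ with $|x|\le\rho$, let $\mathcal H_x$ be the event that the environment seen from $x$ lies in $\good_n$ and satisfies $|z_n|\le r$. By translation invariance, all these events have the same probability.

On $\mathcal H_x$, let $U$ be the winning island of the walk started at $x$. It lies within distance $2r$ of $x$ and belongs to $\cU_n$. The walk started at $x$ may first go straight to the origin. Together with Proposition~\ref{pr:unique}, this gives
\[
e^{-C\rho}Z_n\le\sum_yZ_n(x,y)\le n^C\gL_U^n .
\]
A shortest path from the origin to $U$ gives $F_U(\gL_U)\ge e^{-C\rho}\gL_U^n$. Therefore $F_U(\gL_U)>e^{-\eta_*n/4}Z_n$ if $c_1$ is small. By~\eqref{eq:lose}, $U$ is a contender for the walk started at the origin.

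Distinct points $x$ give distinct boxes, and there are at least $cL^{70d}$ such points. Proposition~\ref{pr:count} then yields $\bbP(\mathcal H_0)\le CL^{-5d}$. We conclude with Proposition~\ref{pr:good}.
\end{proof}

\appendix

\section{Spectral estimates}\label{app:spec}

For a cube $Q$ of side $s$, let $\mathcal D_Q(f)=\frac1{2d}\sum(f(x)-f(y))^2$, where the sum runs over the edges inside $Q$. Let $\bar f$ be the mean of $f$ on $Q$. The discrete Poincar\'e inequality states that $\sum_Q(f-\bar f)^2\le Cs^2\mathcal D_Q(f)$.

Suppose that a proportion at least $\varrho$ of the sites of $Q$ are obstacles. Then
\[
\varrho|Q|\bar f^2\le2\sum_Q\go f^2+2\sum_Q(f-\bar f)^2 .
\]
It follows that
\begin{equation}\label{eq:poincare}
\mathcal D_Q(f)+b\sum_Q\go f^2\ge c\varrho\,s^{-2}\sum_QWf^2,
\end{equation}
with $c=c(d,\beta)$. The same bound holds with $\varrho=1$, whatever the obstacles, when $\bar f=0$. For any partition of $\Z^d$ into cubes, the sum of the left-hand sides of~\eqref{eq:poincare} is at most $\langle f,(W-P)f\rangle$.

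\begin{proof}[Proof of Lemma~\ref{lem:agmon}]
Apply~\eqref{eq:poincare} to the cells. For a suitable $c_0$ and every finitely supported $f$, we get
\begin{equation}\label{eq:coercive}
\langle f,(W-P)f\rangle\ge8\eps\big(\|f\|_W^2-\|f\ind_\cC\|_W^2\big).
\end{equation}
The last term can be omitted if $f$ has mean zero on each clearing. This amounts to at most $k$ linear constraints, so (a) follows from the min-max principle.

In (b), if $D$ does not meet $\cC$, then~\eqref{eq:coercive} contradicts $\gL e^{-q}\ge1-4\eps$. Otherwise, let $\varphi=\sqrt\eps\dist(\cdot,\cC\cap D)$ and $u=e^\varphi f$. Testing the equation against $e^{2\varphi}f$ gives
\[
\langle u,(\gL We^{-q}-P)u\rangle=\sum_{x,y}P(x,y)u(x)u(y)\big(\cosh(\varphi(x)-\varphi(y))-1\big)\le\eps\|u\|_W^2 .
\]
By~\eqref{eq:coercive}, the left-hand side is at least $4\eps\|u\|_W^2-8\eps\|u\ind_\cC\|_W^2$. Since $u=f$ on $\cC$, we obtain $3\|u\|_W^2\le8\|f\|_W^2$.
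\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:paths}]
(a) Let $\gL'$ be the top eigenvalue in $D$ when $W$ is replaced by $We^{-q}$. By the analogue of~\eqref{eq:spec}, the left-hand side of~\eqref{eq:up} is at most $Cn^d(\gL')^k$. It thus suffices to show that $\gL'\le\gL+e^{-L^2}$. We may assume that $\gL'\ge1-2\eps$.

Let $f$ be a corresponding eigenfunction with $\langle f,We^{-q}f\rangle=1$. The forest is at distance more than $R$ from $\cC\cap D$, so Lemma~\ref{lem:agmon}(b) gives $\|f\ind_\cF\|\le Ce^{-\sqrt\eps R}\le e^{-cL^3}$. Islands are not adjacent to each other. Summing over the islands that meet $D$,
\[
\gL'=\langle f,Pf\rangle\le\sum_U\gL_U\|f\ind_U\|_W^2+Ce^{-cL^3}\le\gL+e^{-L^2}.
\]

(b) Group the cells into cubes of side $(k_0+1)\ell$. On $\cG_n$, each such cube that meets $U$ contains a cell that is not a clearing. Applying~\eqref{eq:poincare} to these cubes gives $\gL_U\le1-cL^{-2}$.

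Let $\chi$ be the principal Dirichlet eigenfunction of $P$ in $U$, with eigenvalue $\gL^0$. It is a product of sine functions, so $cL^{-8d}\le\chi\le1$ on $U$ and $\gL^0\ge1-CL^{-8}$. Computing $\langle\chi,Pf_U\rangle$ in two ways, we find
\[
b\,\gL_U\sum_U\go\chi f_U=(\gL^0-\gL_U)\langle\chi,f_U\rangle\ge cL^{-2-8d}.
\]
As $|U|\le L^{8d}$, some obstacle $x\in U$ satisfies $f_U(x)\ge cL^{-2-16d}$. This implies the claim.
\end{proof}

\section{Proof of Lemma~\ref{lem:prob}}\label{app:prob}

Choose $c_2=c_2(d,p)>0$ such that a cube of side $s=\lfloor c_2L^{1/d}\rfloor$ satisfies $p^{s^d}\ge n^{-1/4}$. There are at least $\sqrt n/L$ disjoint cubes of this size within distance $\sqrt n$ of the origin. Reveal them one after the other and use~\eqref{eq:FE}. The probability that each of them contains an obstacle is at most
\[
(1-n^{-1/4})^{\sqrt n/L}\le e^{-n^{1/5}}.
\]
An empty cube $U$ of side $s$ has $\gL_U=\cos(\pi/(s+1))$. If there is one, a shortest path to it and~\eqref{eq:low} give $Z_n\ge\exp(-C_2nL^{-2/d})$, with $C_2=C_2(d,\beta,p)$. Since $\eps\ge c_0(2\delta)^{-2}L^{-2/d}$, we can choose $\delta$ so small that $C_2L^{-2/d}\le\kappa\eps/10$. This proves the second bound.

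Let $\alpha=p\delta^d/(16d)$. By Chernoff's bound for the binomial law, a cell is a clearing with conditional probability at most $e^{-p\ell^d/8}\le n^{-2d\alpha}$, given the environment outside it. A ball of radius $n^\alpha$ meets at most $Cn^{d\alpha}$ cells. It therefore meets $k_0+1$ clearings with probability at most $(Cn^{-d\alpha})^{k_0+1}$. We take $k_0=\lceil4/\alpha\rceil$ and sum over the centres in $\bbB_{2n}$. This gives $\bbP(\cG_n^c)\le n^{-2d}$. \qed

\end{document}
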